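\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\Dw}{\mathcal D_{\{w\}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title[Convolution equations beyond ultradistributions]{Convolution equations beyond ultradistributions and a negative Beurling--Malliavin theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
L. Zsid\'o has shown that some ultradifferential operators with constant coefficients are surjective on no space of ultradistributions. We prove that the obstruction lies in the requirement that test functions can be multiplied. Among translation invariant theories with this property, the Denjoy--Carleman theory is already the largest. Without it, Lipschitz weights define larger sheaves of generalized functions, still dual to spaces of compactly supported functions, and every non-zero ultradifferential operator with constant coefficients on $\R^d$ is surjective on one of them. For $d=1$ the same holds for every non-zero convolution operator with compactly supported kernel. For $d\ge2$ it does not: there is a non-zero $\mu\in C_c^\infty(\R^d)$ such that $\mu*\D'$ contains no non-zero distribution of small support. This follows from the failure of both forms of the Beurling--Malliavin multiplier theorem in several variables: a Lipschitz weight, or an entire function of exponential type, can have a multiplier of finite type and none of small type.
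\end{abstract}

\maketitle

\section{Introduction}

This paper determines which convolution equations can be solved in a theory of generalized functions based on compactly supported test functions.

For distributions the answer is the slow decrease condition of Ehrenpreis \cite{E}. When it fails, one shrinks the space of test functions and passes to ultradistributions (\cite{Ch}, \cite{Ci}). Cior\u anescu and Zsid\'o \cite{CZ2} proved that this succeeds for the $\omega$-ultradifferential operators of convergence type whenever
\begin{equation}\label{mild}
\int_1^{\infty}\frac{\ln|\omega(t)|}{t^2}\,\ln\frac{t}{\ln|\omega(t)|}\,dt<+\infty .
\end{equation}
Zsid\'o \cite{Z} proved that for every other $\omega$ one of these operators is surjective on no larger space of ultradistributions. Solutions do exist among hyperfunctions \cite{O}, but that theory has no compactly supported test functions. We study what lies between the two.

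In Section 2 we fix the notion of a test space. If a test space is an algebra, then it contains some $\D_\omega$ (Theorem \ref{max}). So the negative result of \cite{Z} cannot be avoided by a larger theory of the customary kind. We then attach a test space $\Dw$ to Lipschitz weights $w$ which need be neither monotone nor subadditive. In general $\Dw$ is not an algebra, so that partitions of unity cannot be applied. Nevertheless its dual is a sheaf (Theorem \ref{sheaf}).

The earlier theories defined by weights on the Fourier side (\cite{Bj}, \cite{CZ1}, \cite{BMT}, \cite{Ab}) use weights having an increasing non-quasianalytic majorant. Generalized functions with local properties have also been built algebraically, as convolution quotients (\cite{Bo}, \cite{Bu}, \cite{BeM}). Burzyk's Paley--Wiener theorem \cite{Bu} for such quotients is the closest precedent we know for the one-dimensional case of our spaces.

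Section 3 contains the main results. Theorem \ref{crit} is a necessary and sufficient minimum modulus condition for an operator to have a fundamental solution in the dual of some test space. When it holds, the operator is surjective on some $\Dw'$. The condition is satisfied by every non-zero ultradifferential operator with constant coefficients in every dimension, and by every non-zero convolution operator on the line (Theorem \ref{pos}). In each dimension $d\ge2$ it is violated by a convolution operator with a kernel in $C_c^\infty$ (Theorem \ref{nodiv}).

The last statement depends on a question of independent interest. By the theorem of Beurling and Malliavin \cite{BM}, a Lipschitz function $b\ge0$ on $\R$ has the following property:
\begin{quote}
if $|\widehat\varphi|\le e^{-b}$ for one compactly supported $\varphi\ne0$, then there are such $\varphi$ with arbitrarily small support.
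\end{quote}
Likewise, if an entire function of one variable is a quotient $\widehat\mu/\widehat\nu$ of Fourier transforms of compactly supported measures, then $\nu$ can be chosen with arbitrarily small support.

H\"ormander \cite{H1} pointed out in 1968, in connection with convolution equations, that no analogue of the Beurling--Malliavin theorems was known in several variables. Cohen \cite{Co} obtained one for weights satisfying symbol estimates and a growth condition along lines. Vasilyev \cite{V} treated radial weights and asked about the version for entire functions, which Bergman \cite{Be} proved in the radial case. Wei \cite{W} showed that the property displayed above holds on $\R^d$ when only radial $\varphi$ are admitted.

We prove that without symmetry both statements are false for every $d\ge2$ (Theorems \ref{noBM} and \ref{noquot}). Our examples do have multipliers, so they satisfy every condition which is necessary for the existence of a multiplier.

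Section 4 collects the facts on plurisubharmonic functions used throughout. As in \cite{Co}, we solve the multiplier problems with plurisubharmonic functions first and pass to entire functions by H\"ormander's $L^2$ estimates. Section 5 proves the two theorems of Section 2, and Section 6 proves the surjectivity theorems. The negative results are proved in Section 7. There the key step is Lemma \ref{dip}. Its gluing with a small logarithmic pole is a device known from the extension of plurisubharmonic functions from subvarieties (see \cite{CGZ}).

We write $\zeta=\xi+i\eta\in\C^d$, $\br\zeta=2+|\zeta|$ and $\widehat\varphi(\zeta)=\int\varphi(x)e^{-ix\cdot\zeta}dx$. Further, $\check\varphi(x)=\varphi(-x)$, $\D=C_c^\infty(\R^d)$, and $B_r$ is the closed ball of radius $r$ about $0$ in $\R^d$. ``Plurisubharmonic'' is shortened to ``psh'', and the constant $-\infty$ does not count as psh.

\section{Theories of generalized functions}

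As in \cite{CZ1} and \cite{Z}, let $\mathbf\Omega$ be the set of products $\omega(z)=\prod_j(1+iz/t_j)$ with $0<t_1\le t_2\le\dots\le+\infty$, $t_1<+\infty$ and $\sum_j1/t_j<+\infty$. The space $\D_\omega$ consists of those $\varphi\in\D$ for which $\widehat\varphi(\xi)\,\omega(|\xi|)^n$ is bounded on $\R^d$ for every $n$. It carries its usual inductive limit topology. This scale is equivalent to the scale of non-quasianalytic Denjoy--Carleman classes (see \cite{Z}, Section 2).

By a \emph{test space} we mean a vector space $\B\subset\D$ which is a sequentially complete inductive limit of a sequence of Fr\'echet spaces and has the following properties:
\begin{itemize}
\item[(T1)] its topology is stronger than that of pointwise convergence;
\item[(T2)] if $K$ is compact and $U\supset K$ is open, some $\chi\in\B$ with support in $U$ equals $1$ on $K$;
\item[(T3)] for every $\varphi\in\B$, the map $t\mapsto\varphi(\cdot-t)$ is continuous from $\R^d$ into $\B$.
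\end{itemize}
The spaces of Schwartz, Roumieu, Komatsu, Beurling--Bj\"orck and Cior\u anescu--Zsid\'o are all test spaces. The axioms for an ultradistribution theory in \cite{CZ1} and \cite{Z} do not list (T3) or completeness. On the other hand they require, among other things, that $\B$ be an algebra. For test spaces this requirement is very restrictive.

\begin{theorem}\label{max}
If a test space $\B$ is closed under pointwise multiplication, then $\D_\omega\subset\B$, with continuous inclusion, for some $\omega\in\mathbf\Omega$.
\end{theorem}

We now describe the test spaces which go beyond this bound. For $a>0$ let $P_a$ be the set of psh functions $u$ on $\C^d$ with $u(\zeta)\le a|\eta|$. The Phragm\'en--Lindel\"of theorem on the lines $\xi+\C\eta$ shows that, for psh $u$,
\begin{equation}\label{PL}
u\le a|\zeta|+C\ \text{ on }\C^d\quad\text{and}\quad u\le0\ \text{ on }\R^d\quad\Longrightarrow\quad u\in P_a .
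\end{equation}
Let $\mathbf L$ be the set of Lipschitz functions $\R^d\to[0,+\infty)$. The \emph{type} of $b\in\mathbf L$ is
\[
\sigma(b)=\inf\{a>0:\ u\le-b\text{ on }\R^d\text{ for some }u\in P_a\}\in[0,+\infty].
\]
It is monotone, subadditive and positively homogeneous, and adding a constant to $b$ does not change it. If $\varphi\ne0$ is integrable, is supported in a ball of radius $a$, and satisfies $|\widehat\varphi|\le Ce^{-b}$ on $\R^d$, then $\sigma(b)\le a$. Corollary \ref{mult} gives a converse.

In particular, $\ln\br\xi$ has type $0$. So does $\ln|\omega(|\xi|)|$ for $\omega\in\mathbf\Omega$, because $\D_\omega$ contains non-zero functions with arbitrarily small support. We will use the theorem of Beurling and Malliavin \cite{BM}, and its radial version (\cite{V}, Theorem 1), in the following form. If $b\in\mathbf L$, and either $d=1$ or $b$ is radial, then
\begin{equation}\label{BM}
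\int_{\R^d}b(\xi)\br\xi^{-d-1}d\xi<+\infty\quad\Longrightarrow\quad\sigma(b)=0 .
\end{equation}

Let $\mathbf W$ be the set of even $w\in\mathbf L$ such that $\sigma(w)<+\infty$ and $\ln\br\xi=o(w(\xi))$ at infinity. It is closed under addition. For $w\in\mathbf W$ and open $U\subset\R^d$ put
\[
\Dw(U)=\Big\{\varphi\in C_c^\infty(U):\ \|\varphi\|_\eps:=\sup_{\R^d}|\widehat\varphi|\,e^{\eps w}<+\infty\ \text{ for some }\eps>0\Big\},
\]
and write $\Dw=\Dw(\R^d)$. If the compact sets $K_n$ exhaust $U$, we regard $\Dw(U)$ as the inductive limit of the Banach spaces $\{\supp\varphi\subset K_n,\ \|\varphi\|_{1/n}<+\infty\}$. By Montel's theorem the linking maps are compact. Hence $\Dw(U)$ is complete and reflexive, each of its bounded sets is bounded in one of the Banach spaces, and the strong dual $\Dw'(U)$ is a Fr\'echet space (\cite{MV}, Chapter 25).

\begin{theorem}\label{sheaf}
Let $w\in\mathbf W$.
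\begin{itemize}
\item[(i)] $\Dw$ is a test space.
\item[(ii)] $U\mapsto\Dw'(U)$ is a sheaf on $\R^d$, and it contains the sheaf of distributions.
\item[(iii)] If $\omega\in\mathbf\Omega$ and $\ln|\omega(|\xi|)|=o(w(\xi))$, then $\Dw$ is continuously and densely included in $\D_\omega$, so that $\D_\omega'\subset\Dw'$. For each $\omega\in\mathbf\Omega$ there is such a $w$.
\end{itemize}
\end{theorem}

\section{Convolution operators and the main results}

Let $\mathbf F$ be the set of entire functions $f\not\equiv0$ of exponential type on $\C^d$ such that $\ln|f|\le b$ on $\R^d$ for some $b\in\mathbf L$ of type $0$. Let $\mathbf F_0$ consist of the $f\in\mathbf F$ of exponential type $0$. Then $\mathbf F$ contains the Fourier transform of every non-zero distribution or ultradistribution with compact support. The set $\mathbf F_0$ contains the symbol of every non-zero $\omega$-ultradifferential operator with constant coefficients, whether or not it is of convergence type.

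We normalize the operator $f(D)$ by $\widehat{f(D)\varphi}=f\widehat\varphi$. Thus $\widehat\mu(D)$ is convolution with $\mu$. On a dual space, $f(D)$ means the transpose of $f(-D)$. We say that $f(D)$ \emph{has a fundamental solution in} $\B'$ if $f(-D)$ maps the test space $\B$ into itself and some $E\in\B'$ satisfies $E(f(-D)\varphi)=\varphi(0)$ for all $\varphi\in\B$.

The smallness of $f$ near a real point $\xi$ is measured by
\[
\beta_f(\xi)=\min\Big\{r\ge0:\ \max_{h\in\C^d,\,|h|\le r}|f(\xi+h)|\ge e^{-r}\Big\}.
\]
This function is $1$-Lipschitz, and
\begin{equation}\label{beta}
|f(\xi+h)|\le e^{-\beta_f(\xi)}\qquad\text{whenever }\beta_f(\xi)>0\text{ and }|h|\le\beta_f(\xi).
\end{equation}
The minimum modulus condition studied in \cite{CZ2} and \cite{Z} provides an increasing non-quasianalytic majorant of $\beta_f$. For general test spaces the relevant quantity is the type of $\beta_f$ itself.

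\begin{theorem}\label{crit}
For $f\in\mathbf F$ the following are equivalent:
\begin{itemize}
\item[(i)] $\sigma(\beta_f)=0$.
\item[(ii)] There is $w_0\in\mathbf W$ such that $f(D)$ maps $\Dw'$ continuously onto itself for every $w\in\mathbf W$ with $w\ge w_0$.
\item[(iii)] $f(D)$ has a fundamental solution in the dual of some test space.
\end{itemize}
\end{theorem}

\begin{theorem}\label{pos}
The conditions of Theorem \ref{crit} hold in each of the following cases:
\begin{itemize}
\item[(a)] $f\in\mathbf F_0$, in any dimension;
\item[(b)] $f\in\mathbf F$ and $d=1$;
\item[(c)] $f\in\mathbf F$ is rotation invariant.
\end{itemize}
In case {\rm(a)} we have, moreover, $f(D)\Dw'(U)=\Dw'(U)$ for every convex open set $U$ and every $w\ge w_0$ in $\mathbf W$.
\end{theorem}

By Theorem \ref{sheaf}, $w$ can be chosen so that $\Dw'$ contains any prescribed $\D_\omega'$. For the operators of \cite{Z} we obtain the following.

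\begin{corollary}
Let $d=1$ and let $\omega\in\mathbf\Omega$ violate \eqref{mild}. There is an $\omega$-ultradifferential operator of convergence type which is surjective on some $\Dw'\supset\D_\omega'$, but has no fundamental solution in the dual of any test space that is an algebra.
\end{corollary}

\begin{proof}
By \cite{Z}, Theorem 3.11, some non-zero operator of this kind has no fundamental solution in $\D_\rho'$ for any $\rho\in\mathbf\Omega$ with $|\rho|\ge|\omega|$ on $\R$. Theorem \ref{pos}(a) applies to it. Suppose that it has a fundamental solution in $\B'$, where $\B$ is an algebra. Theorem \ref{max} gives $\D_{\omega_1}\subset\B$ for some $\omega_1$. Restricting the solution to $\D_\rho$ with $\rho=\omega\omega_1$ gives a contradiction.
\end{proof}

Cases (b) and (c) rest on the fact that a Lipschitz function of one variable, or a radial one, has type $0$ or $+\infty$. Our main negative result is that this alternative does not hold in general.

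\begin{theorem}\label{noBM}
For every $d\ge2$ there is a Lipschitz function $b:\R^d\to[0,+\infty)$ with $0<\sigma(b)<+\infty$. Thus $|\widehat\varphi|\le e^{-b}$ on $\R^d$ for some non-zero $\varphi\in\D$, but for no non-zero integrable $\varphi$ supported in a ball of radius less than $\sigma(b)$.
\end{theorem}

It has two consequences.

\begin{theorem}\label{nodiv}
For every $d\ge2$ there are a non-zero $\mu\in\D$ and $r>0$ such that $\mu*\D'$ contains no non-zero distribution supported in a ball of radius $r$. Convolution with $\mu$ has no fundamental solution in the dual of any test space.
\end{theorem}

\begin{theorem}\label{noquot}
For every $d\ge2$ there are $r>0$ and an entire function $F$ of exponential type on $\C^d$ with the following properties. We have $F=\widehat\mu/\widehat\nu$ for some non-zero $\mu,\nu\in\D$. There is no such representation by compactly supported distributions in which $\nu$ is supported in a ball of radius $r$.
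\end{theorem}

\section{On the type of a Lipschitz function}

We use the standard gluing rule repeatedly. Suppose that $u$ is psh, that $v$ is psh on an open subset, and that $\limsup v\le u$ at the boundary of that subset. Then replacing $u$ by $\max(u,v)$ on the subset gives a psh function.

For example, put
\[
G(\zeta)=\begin{cases}\max\big(1-|\xi|^2+2|\eta|^2,\ 3|\eta|\big),&|\zeta|\le1,\\ 3|\eta|,&|\zeta|\ge1.\end{cases}
\]
On the unit sphere the first entry equals $3|\eta|^2\le3|\eta|$. So $G$ is psh and $4$-Lipschitz, and
\[
G(\xi)=(1-|\xi|^2)^+\ \text{ on }\R^d,\qquad 0\le G-3|\eta|\le1 .
\]
Moreover, $G-\frac12|\zeta|^2$ is pluriharmonic for $|\zeta|<1/4$.

\begin{lemma}\label{horm}
Let $u$ be psh and $L$-Lipschitz on $\C^N$, and let $u\ge0$ on a complex linear subspace $\Sigma$. There is an entire function $F$ with $F=1$ on $\Sigma$ and $|F(z)|\le C\br z^me^{u(z)}$. Here $m$ depends only on $N$, and $C$ only on $N$ and $L$.
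\end{lemma}

\begin{proof}
We use \cite{H2}, Theorem 15.1.3. It states that if $\phi$ is psh with $|\phi(z)-\phi(z')|<C_0$ for $|z-z'|<1$, and $\Sigma$ has codimension $k$, then every entire $g$ on $\Sigma$ for which the right side below is finite has an entire extension $F$ with
\[
\int_{\C^N}|F|^2e^{-\phi}(1+|z|^2)^{-3k}\le(6\pi e^{C_0})^k\int_\Sigma|g|^2e^{-\phi}.
\]
Take $g=1$ and $\phi=2u+(N+1)\ln(1+|z|^2)$, and apply the mean value inequality on unit balls.
\end{proof}

For $u\in P_a$ put
\[
\widetilde u(\zeta)=\sup_{h\in\C^d}\big(u(\zeta+h)-(a+1)|h|\big).
\]
This function is $(a+1)$-Lipschitz, and $u\le\widetilde u\le a|\eta|$. Being a continuous supremum of psh functions, it belongs to $P_a$.

\begin{lemma}\label{reg}
Given $a,L,\lambda>0$, there is $\Lambda\ge1$ such that, for all $u\in P_a$ and all $L$-Lipschitz $b\in\mathbf L$,
\[
u\le-\Lambda b\ \text{ on }\R^d\quad\Longrightarrow\quad\widetilde u\le-\lambda b\ \text{ on }\R^d .
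\]
In particular, $u\le-b$ implies $\widetilde u\le-cb$ on $\R^d$, with $c=c(a,L,d)>0$.
\end{lemma}

\begin{proof}
Fix $\xi$ with $r=b(\xi)>0$. If $|h|\ge\lambda r$, then $u(\xi+h)-(a+1)|h|\le-|h|\le-\lambda r$.

On the polydisc with centre $\xi$ and radius $2\lambda r$ we have $u\le2\sqrt d\,a\lambda r$. On the real cube with centre $\xi$ and half side $r\min(\lambda,1/(2L\sqrt d))$ we have $u\le-\Lambda r/2$. Apply the two constants theorem to one variable after another. This gives
\[
u(\xi+h)\le2\sqrt d\,a\lambda r-\theta\Lambda r/2\qquad(|h|\le\lambda r),
\]
with $\theta=\theta(\lambda,L,d)>0$. For large $\Lambda$ the right side is at most $-\lambda r$. The last assertion follows by taking $\lambda=1$ and replacing $b$ by $b/\Lambda$.
\end{proof}

\begin{corollary}\label{mult}
Let $\sigma(b)<+\infty$. There is $A>0$ such that, for every $\eps>0$, some non-zero $\varphi\in\D$ supported in $B_{A\eps}$ satisfies $|\widehat\varphi|\le e^{-\eps b}$ on $\R^d$.
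\end{corollary}

\begin{proof}
By Lemma \ref{reg} there is a Lipschitz $v$ in some $P_a$ with $v\le-b$ on $\R^d$. Apply Lemma \ref{horm} to $\eps(v-v(0))$ and $\Sigma=\{0\}$. Multiply the result by the Fourier transform of a non-zero element of $\D$ supported in $B_\eps$, and by a small constant. The Paley--Wiener--Schwartz theorem gives the claim with $A=a+1$.
\end{proof}

\begin{lemma}\label{zero}
Let $\sigma(b)=0$. There is a Lipschitz psh function $v$ with $v(0)=0$ and $v\le0$ on $\R^d$ such that, for every $\lambda>0$, we have $v\le-\lambda b$ on $\R^d$ outside a compact set. Moreover, $b=o(w)$ for some $w\in\mathbf W$.
\end{lemma}

\begin{proof}
By Lemma \ref{reg} there are $2$-Lipschitz functions $v_n\in P_1$ with $v_n\le-4^nb$ on $\R^d$. Let $R_n=|v_n(0)|+1$, and consider the pluriharmonic function $q_n=4(|\eta|^2-|\xi|^2)/R_n$. On the sphere $|\zeta|=R_n$ we have
\[
q_n\le8|\eta|-4R_n<v_n+8|\eta| .
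\]
Let $v_n^*$ equal $\max(q_n,v_n+8|\eta|)$ inside this sphere and $v_n+8|\eta|$ outside. Then $v_n^*$ is psh and $10$-Lipschitz, $v_n^*(0)=0$, and $v_n^*\le0$ on $\R^d$. The sum $v=\sum_{n\ge1}2^{-n}v_n^*$ has the same four properties, and $v(\xi)\le-2^nb(\xi)$ for real $|\xi|\ge R_n$.

For the last assertion, apply this to $b+\ln\br\xi$ and put $w(\xi)=-v(\xi)-v(-\xi)$.
\end{proof}

\begin{lemma}\label{upper}
If $b\ge1$ is $L$-Lipschitz, there is an $8L$-Lipschitz psh function $S$ with $b\le S\le2b$ on $\R^d$.
\end{lemma}

\begin{proof}
Put $S(\zeta)=\sup_{\xi_0\in\R^d}b(\xi_0)\,G\big(2L(\zeta-\xi_0)/b(\xi_0)\big)$. At a real point $\xi$ the term with index $\xi_0$ vanishes unless $|\xi-\xi_0|\le b(\xi_0)/2L$. In that case it is at most $b(\xi_0)\le2b(\xi)$. The term with $\xi_0=\xi$ equals $b(\xi)$. All terms are psh and $8L$-Lipschitz, hence so is $S$.
\end{proof}

\begin{lemma}\label{logint}
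If $u\in P_a$ is bounded below in a complex neighbourhood of a real point $\xi_0$, then $\int_{\R^d}|u(\xi)|\br\xi^{-d-1}d\xi<+\infty$.
\end{lemma}

\begin{proof}
For a small $\delta>0$ and all real unit vectors $\theta$, the Poisson inequality gives
\[
\frac1\pi\int_\R\frac{\delta\,|u(\xi_0+t\theta)|}{\delta^2+t^2}\,dt\le a\delta-u(\xi_0+i\delta\theta)\le C .
\]
Now integrate over $\theta$.
\end{proof}

\begin{lemma}\label{support}
Let $\varphi\in\D$ and $\kappa>0$. Let $f$ be entire, with $|f(\zeta)|\le Ce^{\kappa|\zeta|}$ and $f\widehat\varphi\in L^1(\R^d)$. Then $f(D)\varphi$ vanishes outside $\supp\varphi+B_{3\kappa}$.
\end{lemma}

\begin{proof}
Let $k_t$ be the inverse Fourier transform of $f(\xi)e^{-t|\xi|^2}$. Then $k_t*\varphi\to f(D)\varphi$ pointwise as $t\downarrow0$. Shift the integration defining $k_t(x)$ to $\eta=\kappa x/(t|x|)$, and use $\kappa|\xi|\le t|\xi|^2/2+\kappa^2/2t$. We obtain
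\[
|k_t(x)|\le C't^{-d/2}\exp\big(\kappa(5\kappa/2-|x|)/t\big).
\]
This tends to $0$ uniformly for $|x|\ge3\kappa$.
\end{proof}

\section{Localization and multiplication}

The following decomposition takes the place of partitions of unity. The function $\varphi$ is written as an integral of pieces with small supports, and the domain of integration is then cut.

\begin{proposition}\label{split}
Let $w\in\mathbf W$ and let $U_1,\dots,U_n$ be open. Every $\varphi\in\Dw(\bigcup_jU_j)$ is a sum of functions $\varphi_j\in\Dw(U_j)$.
\end{proposition}

\begin{proof}
We may assume that $\varphi\neq0$, $K=\supp\varphi\subset B_a$ and $|\widehat\varphi|\le e^{-1-\eps w}$ on $\R^d$. Put
\[
u=\ln|\widehat\varphi|,\qquad V=\widetilde u,\qquad b=-V|_{\R^d},\qquad L=a+1 .
\]
Then $|\widehat\varphi|\le e^{-b}$ on $\R^d$. By \eqref{PL} we have $u+1\in P_a$, so Lemma \ref{reg} gives $b\ge1+cw$ with $c>0$. Let $S$ be associated with $b$ by Lemma \ref{upper}.

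Fix $0<\delta\le1/4$ and put $\kappa=10L\delta$. The function
\[
\Phi(\zeta,\zeta')=\delta\big(S(\zeta)+V(\zeta')+9L|\eta'|\big)
\]
is psh and Lipschitz on $\C^{2d}$. It is non-negative on the diagonal, since $S(\zeta)\ge b(\xi)-8L|\eta|$ and $V(\zeta)\ge-b(\xi)-L|\eta|$. Lemma \ref{horm} gives an entire function $F$ with
\[
F(\zeta,\zeta)=1,\qquad|F(\zeta,\zeta')|\le C\br\zeta^m\br{\zeta'}^me^{\Phi(\zeta,\zeta')}.
\]
At real points we have
\begin{equation}\label{kernel}
|\widehat\varphi(\xi)F(\xi,\xi')|\le C\,\br\xi^me^{-b(\xi)/2}\,\br{\xi'}^me^{-\delta b(\xi')},
\end{equation}
which decreases rapidly. Let $\Psi(t,s)$ be the inverse Fourier transform of $\widehat\varphi(\xi)F(\xi,\xi')$ on $\R^{2d}$.

For fixed real $\xi'$ we have $|F(\zeta,\xi')|\le C_{\xi'}e^{\kappa|\zeta|}$. So $\Psi(t,s)=0$ for $t\notin K+B_{3\kappa}$, by Lemma \ref{support}. For fixed real $\xi$ we have $|F(\xi,\zeta')|\le C_\xi\br{\zeta'}^me^{\kappa|\eta'|}$. So $\Psi(t,s)=0$ for $s\notin B_\kappa$, by the Paley--Wiener--Schwartz theorem.

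If $\delta$ is small enough, $K+B_{3\kappa}$ can be partitioned into Borel sets $A_j$ with $\overline{A_j}+B_\kappa\subset U_j$. Put
\[
\varphi_j(x)=\int_{A_j}\Psi(t,x-t)\,dt .
\]
Then $\supp\varphi_j\subset U_j$, and
\[
\widehat{\varphi_j}(\xi')=\int_{A_j}e^{-it\cdot\xi'}\Big((2\pi)^{-d}\int e^{it\cdot\xi}\,\widehat\varphi(\xi)F(\xi,\xi')\,d\xi\Big)dt .
\]
By \eqref{kernel} this is $O(\br{\xi'}^me^{-\delta cw(\xi')})$, so $\varphi_j\in\Dw(U_j)$. The inner integral vanishes for $t\notin\bigcup_jA_j$. Hence $\sum_j\widehat{\varphi_j}(\xi')=\widehat\varphi(\xi')F(\xi',\xi')=\widehat\varphi(\xi')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sheaf}]
(i) Property (T1) follows from Fourier inversion. If $\|\varphi\|_\eps<+\infty$, then $t\mapsto\varphi(\cdot-t)$ is continuous for the norm $\|\cdot\|_{\eps/2}$, which gives (T3).

By Corollary \ref{mult}, $\Dw$ contains non-zero functions $\psi$ of arbitrarily small support. Since $w$ is Lipschitz, $\Dw$ is stable under multiplication by characters, so we can arrange that $\int\psi=1$. Convolving $\psi$ with the indicator function of a neighbourhood of $K$ gives (T2).

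(iii) By a translation and a normalization we can arrange instead that $\psi(0)=1$. Choose $k$ with $\widehat k\in\D$ and $\widehat k(0)=1$, and put $\psi_n(x)=\psi(x)\,n^dk(nx)$. Then $\psi_n\in\Dw$, because $\widehat k$ has compact support and $w$ is Lipschitz. The functions $\widehat{\psi_n}$ are uniformly bounded on $\R^d$ and tend to $1$ locally uniformly. Hence, for $\varphi\in\D_\omega$, the functions $\varphi*\psi_n\in\Dw$ converge to $\varphi$ in $\D_\omega$. The continuity of the inclusion is clear, and the existence of $w$ follows from Lemma \ref{zero}.

(ii) The same argument shows that $\Dw(U)$ is dense in $C_c^\infty(U)$, so distributions embed in $\Dw'(U)$.

Let $U=\bigcup_jU_j$, and let $F_j\in\Dw'(U_j)$ agree on the overlaps. By Proposition \ref{split}, each $\varphi\in\Dw(U)$ is a finite sum of functions $\varphi_j\in\Dw(U_j)$. A common extension of the $F_j$ must therefore be given by $F(\varphi)=\sum_jF_j(\varphi_j)$.

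To see that this is well defined, suppose that $\varphi_1+\dots+\varphi_n=0$. Then $\varphi_n$ is supported in $\bigcup_{j<n}(U_j\cap U_n)$, so $\varphi_n=\sum_{j<n}\theta_j$ with $\theta_j\in\Dw(U_j\cap U_n)$. Thus
\[
\sum_{j\le n}F_j(\varphi_j)=\sum_{j<n}F_j(\varphi_j+\theta_j),
\]
which is $0$ by induction on $n$.

Finally, the addition map $\bigoplus_{j\le n}\Dw(U_j)\to\Dw(\bigcup_{j\le n}U_j)$ is a continuous surjection between countable inductive limits of Banach spaces. It is therefore open (\cite{MV}, Chapter 24), and $F$ is continuous.
\end{proof}

The next proof is in the spirit of the Beurling--Domar theorem \cite{Do} that a regular weighted convolution algebra has a non-quasianalytic weight.

\begin{proof}[Proof of Theorem \ref{max}]
By (T1) and the closed graph theorem (\cite{MV}, Chapter 24), multiplication by a fixed element of $\B$ is continuous. Since $\B$ is barrelled, the multiplications by the elements of a bounded set are equicontinuous. Hence the product of two bounded sets is bounded.

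Fix a non-zero $\varphi\in\B$ with $\ell:=-\ln|\widehat\varphi|\ge0$ on $\R^d$, and define the increasing function
\[
\alpha(R)=1+\sup_{|\xi|\le R}\ \inf_{\xi'\in\R^d}\big(\ell(\xi')+\ell(\xi-\xi')\big).
\]
Averaging over $\xi'\in B_R$ gives $\alpha(R)\le1+CR^{-d}\int_{B_{2R}}\ell$. By Fubini's theorem and Lemma \ref{logint},
\[
\int_1^\infty\frac{\alpha(R)}{R^2}\,dR\le1+C'\int_{\R^d}\ell(\xi)\br\xi^{-d-1}d\xi<+\infty .
\]
A theorem of Inozemcev and Mar\v cenko (see \cite{Z}, Theorem 4.3) states that an increasing function with this property satisfies $\alpha\le C+\ln|\omega|$ for some $\omega\in\mathbf\Omega$.

Let $\psi\in\D_\omega$, and choose $\chi\in\B$ equal to $1$ on $\supp\psi$. Let $Q$ be a cube containing $\supp\chi-\supp\varphi$. By (T3) and sequential completeness, the Riemann integrals
\[
\varphi_\xi=\int_Qe^{is\cdot\xi}\varphi(\cdot-s)\,ds\qquad(\xi\in\R^d)
\]
exist in $\B$ and form a bounded set. On $\supp\chi$ we have $\varphi_\xi(x)=\widehat\varphi(\xi)e^{ix\cdot\xi}$. So the functions
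\[
\chi\,\varphi_{\xi'}\,\varphi_{\xi-\xi'}=\widehat\varphi(\xi')\,\widehat\varphi(\xi-\xi')\,\chi\,e^{ix\cdot\xi}\qquad(\xi,\xi'\in\R^d)
\]
form a bounded subset of $\B$. By the definition of $\alpha$, so do the functions $e^{-\alpha(|\xi|)}\chi e^{ix\cdot\xi}$.

If $\supp\chi\subset(-\pi T,\pi T)^d$, then
\[
\psi=(2\pi T)^{-d}\sum_{k\in\mathbb Z^d}\widehat\psi(k/T)\,\chi\,e^{ix\cdot k/T}
\]
pointwise. Since $\sum_k|\widehat\psi(k/T)|e^{\alpha(|k|/T)}<+\infty$, the series converges in $\B$. Hence $\psi\in\B$. The inclusion $\D_\omega\subset\B$ is continuous by the closed graph theorem.
\end{proof}

\section{Proof of the surjectivity theorems}

\begin{lemma}\label{symbol}
Let $f\in\mathbf F$ satisfy $|f(\zeta)|\le Ce^{\kappa|\zeta|}$. Then $\sigma(\beta_f)\le\kappa$, and the Lipschitz function
\[
\gamma_f(\xi)=\sup_{h\in\C^d}\big(\ln^+|f(\xi+h)|-(\kappa+1)|h|\big)
\]
has type $0$.
\end{lemma}

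\begin{proof}
Let $\ln|f|\le b$ on $\R^d$ with $\sigma(b)=0$. Take $v$ from Lemma \ref{zero}, with Lipschitz constant $L$, and let $0<\delta\le1/2L$. The function $\ln^+|f|+\delta v$ is bounded above on $\R^d$, by $C_\delta\ge0$ say. By \eqref{PL},
\[
\ln^+|f|+\delta v-C_\delta\le(\kappa+\delta L)|\eta|\quad\text{on }\C^d .
\]
Hence $\gamma_f\le C_\delta-\delta v$ on $\R^d$, so $\sigma(\gamma_f)\le\delta L$.

The function $u=\ln|f|+\delta v-C_\delta$ belongs to $P_{\kappa+\delta L}$. On $\R^d$ it satisfies $u\le\min(0,\ln|f|)\le-\beta_f$, by \eqref{beta}. So $\sigma(\beta_f)\le\kappa+\delta L$. Now let $\delta\to0$.
\end{proof}

The next lemma uses Ehrenpreis' sequences of cut-off functions.

\begin{lemma}\label{nec}
There is $c_d>0$ with the following property. Let $f\not\equiv0$ be entire, and let $\chi,\mu,\varphi\in\D$ satisfy $\widehat\mu=f\widehat\chi$ and $\supp\varphi\subset B_1$. If $\mu*g=\varphi$ for a continuous function $g$, then $|\widehat\varphi|\le Ce^{-c_d\beta_f}$ on $\R^d$ for some $C$.
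\end{lemma}

\begin{proof}
Fix a smooth probability density $\rho$ supported in $B_1$. Choose $0<c_d\le1$ so that $|\widehat\rho(h)|\le1/e$ for real $|h|\ge1/c_d$. Let $\theta_N$ be the convolution of the indicator function of $B_2$ with $N$ copies of $N^d\rho(Nx)$. Then $\theta_N=1$ on $B_1$, $\supp\theta_N\subset B_3$, and $|\widehat{\theta_N}(h)|\le|B_2|\,|\widehat\rho(h/N)|^N$.

It suffices to consider $\xi$ for which $N=\lfloor c_d\beta_f(\xi)\rfloor\ge1$. We have
\[
\widehat\varphi(\xi)=\int(\mu*g)\,\theta_N\,e^{-ix\cdot\xi}dx=\int g\,k\,dx,\qquad k=\check\mu*(\theta_Ne^{-ix\cdot\xi}).
\]
The support of $k$ lies in a fixed compact set. Splitting the following integral at $|h|=\beta_f(\xi)$ and using \eqref{beta}, we get
\[
\|k\|_\infty\le\int_{\R^d}|\widehat\mu(\xi+h)|\,|\widehat{\theta_N}(-h)|\,dh\le|B_2|\big(e^{-\beta_f(\xi)}\|\widehat\chi\|_{L^1}+e^{-N}\|\widehat\mu\|_{L^1}\big).
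\]
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
(i)$\Rightarrow$(ii). By Lemmas \ref{symbol} and \ref{zero} there is $w_0\in\mathbf W$ with $\beta_f+\gamma_f=o(w_0)$. Let $w\ge w_0$ belong to $\mathbf W$. Since $w$ is even, we may exchange $f(\zeta)$ and $f(-\zeta)$. So we consider $T=f(D)$ on $\Dw$ and prove that its transpose is onto.

We have $\ln^+|f|\le\gamma_f=o(w)$ on $\R^d$. By Lemma \ref{support}, $T$ is therefore a continuous operator on $\Dw$. A continuous linear map between Fr\'echet spaces is onto if, under its transpose, preimages of bounded sets are bounded (\cite{MV}, Theorem 26.1). Since $\Dw$ is reflexive, it suffices to show that $\varphi$ stays in a bounded set when $\psi=T\varphi$ does. We may thus assume that $\varphi\neq0$, $\supp\psi\subset B_a$ and $\|\psi\|_\eps\le1$, with $a$ and $\eps$ fixed.

First we bound the support. Fix a non-zero $\chi\in\Dw$, and write $\ch$ for the convex hull of the support. Since $\varphi*T\chi=\psi*\chi$, the Titchmarsh--Lions theorem gives
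\begin{equation}\label{lions}
\ch\varphi+\ch T\chi=\ch\psi+\ch\chi .
\end{equation}
So $\supp\varphi$ lies in a fixed compact set.

Next we bound $\widehat\varphi$ by the classical division argument. Lemma \ref{reg} gives
\[
\ln|\widehat\psi(\xi+h)|\le(a+1)|h|-c\,w(\xi)\qquad(\xi\in\R^d,\ h\in\C^d),
\]
with $c>0$ independent of $\psi$. Fix $\xi$ and put $r=\beta_f(\xi)+1$. Choose $\zeta_0$ with $|\zeta_0-\xi|\le r$ and $\ln|f(\zeta_0)|\ge-r$. On the ball $|\zeta-\zeta_0|\le2r$ we have
\[
\ln|f|\le M:=\gamma_f(\xi)+3(\kappa+1)r .
\]
The mean of the non-negative function $M-\ln|f|$ over this ball is at most $M+r$. So its mean over the smaller ball $|\zeta-\xi|\le r$ is at most $4^d(M+r)$. The mean value inequality for $\ln|\widehat\varphi|=\ln|\widehat\psi|-\ln|f|$ now gives
\[
\ln|\widehat\varphi(\xi)|\le(a+1)r-c\,w(\xi)+4^d(M+r)\le C-\tfrac c2\,w(\xi),
\]
because $r$ and $M$ are $o(w(\xi))$. Hence $\varphi$ stays in a bounded set.

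(ii)$\Rightarrow$(iii) follows from Theorem \ref{sheaf}(i).

(iii)$\Rightarrow$(i). Let $E\in\B'$ be a fundamental solution. If $\check\psi\in\B$, then $(E*\psi)(x)=E(\psi(x-\cdot))$ is a continuous function of $x$. Given $0<r\le1/2$, choose $\chi\ne0$ supported in $B_r$ with $\check\chi\in\B$, and define $\mu$ by $\check\mu=f(-D)\check\chi\in\B$. Then $\widehat\mu=f\widehat\chi$ and $E*\mu=\chi$. Since $E$ commutes with Riemann integrals in $\B$,
\[
\mu*(E*\chi)=E*(\mu*\chi)=\chi*(E*\mu)=\chi*\chi .
\]
Lemma \ref{nec} gives $|\widehat\chi|^2\le Ce^{-c_d\beta_f}$. Hence $\sigma(\beta_f)\le2r/c_d$, and $r$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
In case (a) the number $\kappa$ in Lemma \ref{symbol} is arbitrary, so $\sigma(\beta_f)=0$. By Lemma \ref{support} the operator $T$ does not enlarge supports, so it acts on each $\Dw(U)$. Letting the support of $\chi$ shrink to $\{0\}$ in \eqref{lions}, we find $\ch\varphi\subset\ch T\varphi$. Therefore the preceding proof applies on every convex open set $U$.

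In cases (b) and (c), $\beta_f$ has finite type by Lemma \ref{symbol}. Lemmas \ref{reg} and \ref{logint} give $\int\beta_f(\xi)\br\xi^{-d-1}d\xi<+\infty$. Since either $d=1$ or $\beta_f$ is radial, \eqref{BM} shows that $\sigma(\beta_f)=0$.
\end{proof}

\section{Proof of the negative Beurling--Malliavin theorem}

We work in $\C^2$ and write $\zeta=(s,t)$. The idea is as follows. On a complexified real line, $|\eta|$ is harmonic away from the real points. On a complexified curved arc it is strictly subharmonic. This allows us to lower $|\eta|$ along the arc by a fixed amount, at an arbitrarily small cost elsewhere (Lemma \ref{dip}). But a psh function which is $\lambda$ times lower on many such arcs is forced to have a Lipschitz constant of order $\lambda$ (Lemma \ref{step}).

Our arc lies on a hyperbola. Put
\[
\phi(s)=1-\sqrt{1+s^2}\quad(|s-1|<\tfrac12),\qquad p=(1,\phi(1)),\qquad\mathbb B=\{|\zeta-p|\le\tfrac1{10}\}.
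\]

\begin{lemma}\label{dip}
There are $c_0>0$ and a compact interval $I\subset(\frac9{10},\frac{11}{10})$ of positive length with the following property. For every $\tau>0$ there is a Lipschitz function $g:\C^2\to\R$, supported in $\mathbb B$, such that
\[
2|\eta|+g\ \text{ is psh},\qquad g\le\tau,\qquad g(s,\phi(s))\le-c_0\ \text{ for }s\in I .
\]
\end{lemma}

\begin{proof}
Put $P=t-\phi(s)$ and $Q=\{|s-1|<r,\ |P|<r\}$. We take $r$ so small that $Q$ lies in the ball of radius $1/40$ about $p$ and that \eqref{lap} below holds.

\emph{Step 1: lowering $|\eta|$ on the curve.} Write $s=x+iy$. The function $m(s)=\im\phi(s)/y$ is real analytic near $s=1$ and equals $\phi'$ on the real axis. So $\partial_xm(1)=\phi''(1)\ne0$. The restriction of $|\eta|$ to the curve $P=0$ is
\[
h(s)=|y|\sqrt{1+m^2}.
\]
Since $ym$ is harmonic, we have $y\Delta m+2\partial_ym=0$. With $\delta_\R$ denoting length measure on the real axis, it follows that
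\begin{equation}\label{lap}
\Delta h=\frac{|y|\,|\nabla m|^2}{(1+m^2)^{3/2}}+2\sqrt{1+m^2}\,\delta_\R\ \ge\ c\,(|y|+\delta_\R)\qquad(|s-1|<r)
\end{equation}
for some $c>0$.

Let $I=[1-r/4,1+r/4]$. Choose smooth functions $\rho,\rho_1\ge0$ supported in $|x-1|<r/2$, with $\rho=1$ on $I$ and $\rho_1\ge|\rho''|$. Choose a smooth $\theta\ge0$ supported in $|y|<r/2$ and equal to $1$ near $0$. The Lipschitz function
\[
\chi(s)=\theta(y)\big(\rho(x)-\tfrac12y^2\rho''(x)+|y|\rho_1(x)\big)
\]
is non-negative and equals $1$ on $I$. Near the real axis,
\[
\Delta\chi=-\tfrac12y^2\rho''''+|y|\rho_1''+2\rho_1\delta_\R .
\]
Hence $\Delta\chi\le C(|y|+\delta_\R)$ everywhere. By \eqref{lap} we can fix $c_0>0$ so that $h-2c_0\chi$ is subharmonic for $|s-1|<r$.

\emph{Step 2: extension to $Q$.} Let $0<\nu<r/2$, and put $\ell=\nu\ln|P|/\ln(1/\nu)$. On $Q$ define
\[
g_1=\begin{cases}\max\big(\ell,\ h(s)-2c_0\chi(s)-2\nu-|\eta|\big),&|P|\le\nu,\\ \ell,&|P|\ge\nu.\end{cases}
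\]
We have $\big|h(s)-|\eta|\big|\le|P|$. So for $|P|\le\nu$ the second entry is at most $-\nu$, which is the value of $\ell$ on $|P|=\nu$. By the gluing rule, $|\eta|+g_1$ is psh on $Q$. Near $P=0$ the second entry is the larger one, so $g_1$ is locally Lipschitz.

The compact set $Z=\{s\in\supp\chi,\ |P|\le r/2\}\subset Q$ does not depend on $\nu$. We have
\[
g_1\le0\ \text{ on }Q,\qquad g_1\ge-3\nu\ \text{ on }Q\setminus Z,\qquad g_1(s,\phi(s))\le-2c_0\ \text{ for }s\in I .
\]

\emph{Step 3: cutting off.} Fix $\psi\in C_c^\infty(Q)$ with $0\le\psi\le1$ and $\psi=1$ near $Z$. The psh function $G_1(\zeta)=G(10(\zeta-p))$ differs from $50|\zeta|^2$ on $Q$ by a pluriharmonic function. So we can fix $C_1>0$, independent of $\nu$, such that $4\psi+C_1G_1$ is psh. Put
\[
g_2=\begin{cases}g_1+4\nu&\text{near }Z,\\ \max(g_1+4\nu\psi,\,0)&\text{on }Q\setminus Z,\\ 0&\text{outside }\supp\psi.\end{cases}
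\]
By the bounds on $g_1$, these formulas agree where their domains overlap. Each of them shows that $|\eta|+g_2+C_1\nu G_1$ is psh in its domain. Finally, let
\[
g=g_2+C_1\nu\,(G_1-30|\eta|).
\]
This function is Lipschitz and supported in $\mathbb B$. If $30C_1\nu\le1$, then $2|\eta|+g$ is psh. Moreover, $g\le(4+C_1)\nu$ everywhere, and $g(s,\phi(s))\le-2c_0+(4+C_1)\nu$ for $s\in I$. It remains to take $\nu$ small.
\end{proof}

Now let $v$ be an $L$-Lipschitz psh function on $\C^2$ with $v(0)=0$ and $v\le0$ on $\R^2$. For $-1\le\alpha\le1$ and $R>0$ put
\[
m_R(\alpha)=\sup\Big\{\frac{v(s,\alpha s)}{\im s}:\ |s|\le R,\ \im s>0\Big\}.
\]
From $v\le L|\eta|$, and from the choice $s=iR$, we see that $|m_R(\alpha)|\le2L$.

\begin{lemma}\label{step}
There are constants $c_2,C_2>0$, depending only on $I$, with the following property. Let $R,\eps>0$, $A\ge0$, $M\ge10$ and $|\alpha|+\eps\le1$. If
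\[
v\big(Rs,\ R(\alpha s+\eps\phi(s))\big)\le-AR\qquad(s\in I),
\]
then
\[
m_{R/M}(\alpha)\le\frac{m_{MR}(\alpha+\eps)+m_{MR}(\alpha-\eps)}2-c_2A+\frac{C_2L}M .
\]
\end{lemma}

\begin{proof}
Replacing $v$ by $v(R\,\cdot)/R$, we may assume that $R=1$. The points in the hypothesis then have norm less than $2$, so $A\le2L$. Put $\delta=1/M$ and $m_\pm=m_M(\alpha\pm\eps)$.

We parametrize the hyperbola by
\[
\zeta(z)=\frac{(1,\alpha-\eps)}{1-z}-\frac{(1,\alpha+\eps)}{1+z}+(0,2\eps).
\]
For $-1<z<1$ this is the point $(s,\alpha s+\eps\phi(s))$ with $s=2z/(1-z^2)$. The interval $I$ corresponds to an interval $J\subset(\frac13,\frac12)$. The function
\[
H(z)=v(\zeta(z))-m_-\im\frac1{1-z}-m_+\im\frac{-1}{1+z}
\]
is bounded and subharmonic in the domain $\{\im z>0,\ |z\pm1|>\delta\}$, and continuous up to the boundary. On the real part of the boundary $H\le0$, and on $J$ we have $H\le-A$.

On the semicircle $|z-1|=\delta$ the number $s'=1/(1-z)$ satisfies $|s'|=M$ and $\im s'>0$, while $|\zeta(z)-s'(1,\alpha-\eps)|\le3$. So $v(\zeta(z))\le m_-\im s'+3L$, and hence $H\le5L$ there. The same bound holds on the semicircle $|z+1|=\delta$.

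Let $\varpi_J$ and $\varpi_\delta$ be the harmonic measures, in the upper half-plane, of $J$ and of $[-1-\delta,-1+\delta]\cup[1-\delta,1+\delta]$. We have $\varpi_\delta\ge1/2$ on both semicircles. The maximum principle gives
\[
H\le14L\,\varpi_\delta-A\,\varpi_J .
\]
In the half-disc $|z|\le\delta$, $\im z\ge0$, we have, with constants depending only on $I$,
\begin{gather*}
\varpi_\delta(z)=O(\delta^2),\qquad\varpi_J(z)\ge2c_2\im z,\\
\zeta(z)=2z(1,\alpha)+O(\delta^2),\qquad\im\frac{\pm1}{1\mp z}=\im z+O(\delta^2).
\end{gather*}
Therefore the subharmonic function
\[
v(2z,2\alpha z)-(m_++m_--2c_2A)\im z
\]
is at most $CL\delta^2$ in this half-disc. It is non-positive on the diameter. For $|z|\le\delta/2$, the harmonic measure of the circular part of the boundary is at most $C\im z/\delta$. So the function is at most $2C_2L\delta\im z$ for $|z|\le\delta/2$. Putting $s=2z$ completes the proof.
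\end{proof}

\begin{proof}[Proof of Theorem \ref{noBM}]
Let first $d=2$.

\emph{Construction of $b$.} For $n\ge1$ let $g_n$ be given by Lemma \ref{dip} with $\tau=2^{-n}$. Choose an integer $q_n\ge4$ which exceeds the Lipschitz constant of $g_n$. Put
\[
\eps_n=1/q_n,\qquad N_n=q_n^2,\qquad\varrho_1=1,\qquad\varrho_{n+1}=\varrho_nN_n^{2N_n}.
\]
For integers $j,k$ with $1\le j\le N_n$ and $|k|<q_n$ put
\[
R_{nj}=\varrho_nN_n^{2j-1},\qquad A_{njk}(s,t)=\Big(\frac s{R_{nj}},\ \frac{t-k\eps_ns}{\eps_nR_{nj}}\Big).
\]
With $G$ now taken in one variable, define
\[
u(\zeta)=16|\eta|+\sum_{n\ge1}\sum_{j=1}^{N_n}\eps_n^2R_{nj}\Big[\sum_{|k|<q_n}g_n(A_{njk}\zeta)+2^{-n}\big(G(2s/R_{nj})-1\big)\Big].
\]

The terms containing $G$ are psh and vanish at the origin. Their Lipschitz constants add up to at most $\sum_n8\cdot2^{-n}N_n\eps_n^2=8$. So their sum is a Lipschitz psh function.

The supports of the functions $g_n\circ A_{njk}$ are compact, pairwise disjoint, and form a locally finite family. Indeed, the condition $|s/R_{nj}-1|\le1/10$ determines $n$ and $j$. For different $k$, the second coordinates of $A_{njk}\zeta$ then differ by at least $9/10$, while $\mathbb B$ has diameter $1/5$. Since $\|A_{njk}\|\le3/(\eps_nR_{nj})$, each function $\eps_n^2R_{nj}\,g_n\circ A_{njk}$ is $3$-Lipschitz. Hence $u$ is Lipschitz.

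To prove that $u$ is psh, it is now enough to treat $16|\eta|+\eps^2R\,g_n\circ A$ for a single triple $(n,j,k)$; we drop the indices. Let $T=\eps^2RA$, that is,
\[
T\eta=\big(\eps^2\eta_1,\ \eps(\eta_2-k\eps\eta_1)\big).
\]
Since $A$ has real coefficients, Lemma \ref{dip} shows that $2|T\eta|+\eps^2R\,g_n\circ A$ is psh. So it suffices to see that $8|\eta|-|T\eta|$ is convex.

A function on $\R^2$ which is positively homogeneous of degree one is convex if its restriction $p_0$ to the unit circle is smooth and satisfies $p_0+p_0''\ge0$. For $|\eta|$ this expression equals $1$. For $|T\eta|$ it equals $(\det T)^2/|T\eta|^3$. This is at most $8$, because $\det T=\eps^3$ and $|T\eta|\ge\eps^2|\eta|/2$. So $u$ is psh.

On $\R^2$ we have $G(2s/R_{nj})-1\le0$, and this function equals $-1$ at the real points of the supports of the $g_n\circ A_{njk}$. Since $g_n\le2^{-n}$, every square bracket is non-positive on $\R^2$. Thus $b=-u|_{\R^2}$ belongs to $\mathbf L$. As $u$ is Lipschitz, it lies in some $P_a$, and so $\sigma(b)<+\infty$. Moreover,
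\begin{equation}\label{arcs}
b\big(R_{nj}s,\ R_{nj}(k\eps_ns+\eps_n\phi(s))\big)\ge c_0\,\eps_n^2R_{nj}\qquad(s\in I).
\end{equation}

\emph{The type of $b$ is not zero.} Suppose that $\sigma(b)=0$. Let $v$ be given by Lemma \ref{zero}, with Lipschitz constant $L>0$. Let $\lambda>0$ be arbitrary. Choose $n$ so large that $v(\xi)\le-\lambda b(\xi)$ for real $|\xi|\ge\varrho_n$, and drop the index $n$. For $0\le j\le N$ put
\[
r_j=\varrho N^{2j},\qquad\mu_j=\max_{|k|\le q}\big(m_{r_j}(k\eps)-5L(k\eps)^2\big).
\]
Then $|\mu_j|\le2L$. For $|k|=q$ the expression under the maximum is at most $-3L$, so the maximum is attained at some $|k|<q$.

Let $1\le j\le N$, and let $k$ realize $\mu_{j-1}$. By \eqref{arcs}, Lemma \ref{step} applies with $\alpha=k\eps$, $R=R_j$, $M=N=\eps^{-2}$ and $A=c_0\lambda\eps^2$. We have $R_j/M=r_{j-1}$ and $MR_j=r_j$, and the mean of $(\alpha+\eps)^2$ and $(\alpha-\eps)^2$ is $\alpha^2+\eps^2$. Hence
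\[
\mu_{j-1}\le\mu_j+(5L+C_2L-c_0c_2\lambda)\,\eps^2 .
\]
Adding these $N=\eps^{-2}$ inequalities gives $c_0c_2\lambda\le(9+C_2)L$. Since $\lambda$ was arbitrary, this is a contradiction. So $\sigma(b)>0$.

For $d>2$ take the function $b(\xi_1,\xi_2)$. Its type is finite. If its type were $0$, the restriction to $\C^2\times\{0\}$ of the function $v$ from Lemma \ref{zero} would give the same contradiction. The existence of $\varphi$ follows from Corollary \ref{mult}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nodiv}]
Take $b$ from Theorem \ref{noBM}, and a non-zero $\mu\in\D$, supported in some $B_a$, with $|\widehat\mu|\le e^{-b}$ on $\R^d$. Put $f=\widehat\mu$. Lemma \ref{reg} gives $\ln|f(\xi+h)|\le(a+1)|h|-cb(\xi)$. Hence $\beta_f\ge cb/(a+2)$, and so $\sigma(\beta_f)>0$. The second assertion now follows from Theorem \ref{crit}.

Suppose that $\mu*g=\varphi\ne0$, where $g\in\D'$ and, after a translation, $\supp\varphi\subset B_r$ with $r\le1/3$. For a non-zero $\chi\in\D$ supported in $B_r$ we have
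\[
(\mu*\chi)*(g*\chi)=\varphi*\chi*\chi\ne0 .
\]
Lemma \ref{nec} gives $c_d\,\sigma(\beta_f)\le3r$, which is false for small $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noquot}]
Take $b$ from Theorem \ref{noBM}. We may assume that $b\ge1$, and we take $S$ from Lemma \ref{upper}. For $k\in\R^d$ apply Lemma \ref{horm} to $S(k+\cdot)-S(k)$ and $\Sigma=\{0\}$. This gives entire functions $F_k$ with
\[
F_k(k)=e^{S(k)},\qquad|F_k(\zeta)|\le C\br{\zeta-k}^me^{S(\zeta)},
\]
where $C$ does not depend on $k$. By Cauchy's estimates there is $\delta>0$ such that $|F_k(\xi)|\ge e^{b(\xi)}/3$ for real $\xi$ with $|\xi-k|\le\delta$.

Let $k$ run through a $\delta$-dense lattice. Let $X_k$ be independent random variables, uniformly distributed in the unit disc, and put
\[
F=\sum_kX_k\br k^{-m-d-1}F_k .
\]
Always $|F|\le C'\br\zeta^me^S$, so $F$ has exponential type. The expectation of $|X_k+z|^{-1}$ is at most $2$ for every $z\in\C$. Conditioning on all variables except one with $|k-\xi|\le\delta$, we see that the expectation of $|F(\xi)|^{-1}$ is $O(\br\xi^{m+d+1}e^{-b(\xi)})$. So we can fix the $X_k$ in such a way that
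\begin{equation}\label{lower}
\int_{\R^d}|F(\xi)|^{-1}e^{b(\xi)}\br\xi^{-m-2d-2}\,d\xi<+\infty .
\end{equation}

By Corollary \ref{mult} and one more convolution with a test function, there is a non-zero $\nu\in\D$ such that $\widehat\nu e^{2b}$ decreases rapidly on $\R^d$. Then $F\widehat\nu$ has exponential type and decreases rapidly on $\R^d$. So $F\widehat\nu=\widehat\mu$ with $\mu\in\D$.

Conversely, suppose that $F\widehat\nu=\widehat\mu$ for compactly supported distributions $\mu$ and $\nu\ne0$, with $\nu$ supported in a ball of radius $r$. After translating and regularizing, we may assume that $\mu,\nu\in\D$ and $\supp\nu\subset B_{2r}$. By \eqref{lower}, $\int|\widehat\nu|e^b<+\infty$. The psh function
\[
u(\zeta)=\int_{[0,1]^d}\ln|\widehat\nu(\zeta+h)|\,dh
\]
satisfies $u\le C+2r|\eta|$ on $\C^d$. By Jensen's inequality, $u\le C-b$ on $\R^d$. Hence $\sigma(b)\le2r$, which is false for $r<\sigma(b)/2$.
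\end{proof}

\end{document}
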